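\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ra}{\rightarrow}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mc}{\mathcal{C}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\mk}{\mathcal{K}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\mx}{\mathcal{X}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\ba}{\mathbb{A}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bff}{\mathbb{F}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
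\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\pf}{\operatorname{pf}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\numberwithin{equation}{section}
\title[Weak approximation up to a 2-group]{Weak approximation up to a 2-group for cubic forms in five or more variables.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth cubic hypersurface of dimension at least 3 over a number field $k$, with $X(k)\neq\emptyset$. A conjecture of Colliot-Th\'el\`ene predicts that $X(k)$ is dense in the adelic points of $X$. We prove this up to a finite elementary abelian 2-group: the closure of $X(k)$ is cut out by finitely many parity conditions, and it contains every adelic point whose components are residual points of tangent lines. In particular weak approximation holds whenever no local parity invariant exists. Nothing is assumed about the shape of the cubic form or about its bad reduction. The proof uses a moduli space of rank 3 sheaves on a cubic surface and its relation to the Cayley plane.
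\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{Motivations.}
Throughout the paper $k$ is a number field.

Let $X\subset\p^{n+1}_k$ be a smooth cubic hypersurface with a rational point. One says that $X$ satisfies weak approximation if $X(k)$ is dense in $X(\mathbf{A}_k)=\prod_vX(k_v)$. This can fail for $n=2$ because of the Brauer--Manin obstruction. For $n\geq3$ that obstruction vanishes, and Colliot-Th\'el\`ene's conjecture \cite{CT03} predicts that weak approximation always holds.

Skinner \cite{Ski} proved the prediction for $n\geq15$, and Harari \cite{Har} proved it for $n\geq3$ when $X$ contains a line defined over $k$. The circle method produces rational points for forms in ten variables, and over $\bq$ for locally soluble forms in nine variables (see \cite{HB}, \cite{Hoo}, \cite{BV}). It does not reach general forms in five or six variables. By geometric methods Swinnerton-Dyer \cite{SD} showed that a cubic surface with a rational point satisfies weak approximation outside a finite set of places. The difficulty therefore lies in a finite set of places, including those of bad reduction.

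At such a place the local points can fall into several classes compatible with chords and tangents. By Manin's theory \cite{Man} these classes have a 2-primary part and a 3-primary part. For example, let $p\equiv1\pmod 3$ be a prime and let $X$ be the threefold
\[x_0^3+x_1^3+x_2^3+px_3^3+p^2x_4^3=0.\]
Reducing $(x_0:x_1:x_2)$ modulo $p$ maps $X(\bq_p)$ onto $E(\bff_p)/3E(\bff_p)\cong(\bz/3)^2$, where $E$ is the Fermat curve. Collinear points have sum zero. So chords and tangents never leave the subgroup generated by the points one starts with, and a global argument is needed to reach the other classes.

In this paper we give such an argument. It settles the 3-primary part of the problem in the whole range $n\geq3$ of the conjecture. The cases we have mainly in mind are cubic threefolds and fourfolds.

\subsection{Results \& Applications.}
Let $K$ be a field containing $k$. Three points $x,y,z\in X(K)$ are \textbf{collinear} if $x+y+z$ is the intersection cycle of $X$ with a $K$-line not contained in $X$. If $z,z,y$ are collinear, we call $y$ a \textbf{tangential point} of $z$. A \textbf{quadratic character} of $X(k_v)$ is a locally constant map $X(k_v)\ra\bff_2$ whose sum over every collinear triple is zero.

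Our main result describes the closure of the rational points.

\begin{theorem}[Theorem \ref{main}]\label{intro1}
Let $X$ be a smooth cubic hypersurface of dimension $n\geq3$ over $k$ with $X(k)\neq\emptyset$. The closure of $X(k)$ in $X(\mathbf{A}_k)$ is the solution set of a finite, possibly empty, system of equations
\[\sum_v\phi_v(x_v)=0,\]
where the $\phi_v$ are quadratic characters, almost all zero.
\end{theorem}

Quadratic characters vanish at tangential points. So Theorem \ref{intro1} contains the following statement, which is what we prove first.

\begin{theorem}[Theorem \ref{tang}]\label{intro2}
Let $X$ be as above and let $\Sigma$ be any finite set of places. If $x_v\in X(k_v)$ is a tangential point for each $v\in\Sigma$, then $(x_v)_{v\in\Sigma}$ is a limit of points of $X(k)$.
\end{theorem}

In the example above a tangential point of $z$ has the same class as $z$. Hence every class contains rational points, and such classes can be prescribed independently at any finite set of places. More generally we get a purely local criterion.

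\begin{coro}[Corollary \ref{mainco}]\label{intro3}
Let $X$ be as above. The set $\Sigma_0$ of places at which $X(k_v)$ has a non-zero quadratic character is finite, and $X(k)$ is dense in $\prod_{v\notin\Sigma_0}X(k_v)$. In particular $X$ satisfies weak approximation if $\Sigma_0=\emptyset$.
\end{coro}

The conjecture says that the system in Theorem \ref{intro1} is always trivial. We do not prove this when $\Sigma_0\neq\emptyset$ (see Remark \ref{open}).

The proof takes place on a cubic surface $S\subset X$. We replace a local point by a rank 3 sheaf close to a sum of three ideal sheaves of points. Certain torsors over the moduli space of these sheaves are double covers of open subsets of twisted Cayley planes, where approximation is easy. This yields a sheaf over a quadratic extension of $k$. We write that sheaf as an extension of a twisted ideal sheaf of four points by a fixed bundle, and then pass from four points to one.

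Several ingredients have antecedents. The torsors are modelled on those of Colliot-Th\'el\`ene and Sansuc \cite{CTS}. Derenthal \cite{Der} and Serganova--Skorobogatov \cite{SS} embedded the universal torsor of $S$ itself in the cone over the Cayley plane. Voisin \cite{Voi} used vector bundles to move zero-cycles on cubic surfaces (see also \cite{AS}), and lowering the degree of a zero-cycle by auxiliary curves goes back to Coray \cite{Cor} (see also \cite{CT20}). Descent from a quadratic extension by taking the third point of a chord was used by Koll\'ar \cite{Kol08}, and for weak approximation over function fields in \cite{TZ}.

\subsection{Notations \& Conventions.}
\begin{itemize}
\item A bar denotes base change to an algebraic closure.
\item For a finite set $\Sigma$ of places, $X(k_\Sigma):=\prod_{v\in\Sigma}X(k_v)$. An \'etale $k$-algebra $k'$ of degree $r$ is \textbf{split at $\Sigma$} if $k'\otimes k_v\cong k_v^r$ for all $v\in\Sigma$.
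\item Sets of $k_v$-points carry the $v$-adic topology, while \textbf{general} refers to the Zariski topology. On a smooth irreducible variety, every non-empty open set of $k_v$-points contains general points.
\item If $x\neq y$ span a line not contained in $X$, then $x\circ y$ is its third point on $X$. A \textbf{second tangential point} is a tangential point of a tangential point.
\item For a surface $S$, we write $S^{[m]}$ for the Hilbert scheme of $m$ points and $I_Z$ for the ideal sheaf of $Z$.
\item $\Br(Y):=H^2_{\text{\'et}}(Y,\gm)$.
\end{itemize}

\subsection{Plan of the paper.}
Section 2 collects the facts we need on chords, tori, the Cayley plane and Brauer classes. Section 3 is geometric. There we study matrices of linear forms (\S\ref{matrices}), introduce the moduli space (\S\ref{stacks}), relate it to the Cayley plane (\S\ref{cover}), and pass from sheaves back to points (\S\ref{back}). The theorems are proved in Section 4.

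\section{Preliminaries.}

\subsection{Chords and tangents.}
Let $X$ be a smooth cubic hypersurface of dimension $n\geq2$ with $X(k)\neq\emptyset$. Then $X$ is unirational over $k$ (see \cite{Kol02}), so $X(k)$ is Zariski dense.

\begin{lemma}\label{move}
Let $(x_v)\in X(k_\Sigma)$. There are open neighbourhoods $O_v$ of $x_v$ with the following property. For every \'etale $k$-algebra $k'$ of degree $r$ split at $\Sigma$, the set $X(k')\cap\prod_{v\in\Sigma}O_v^r$ is either empty or dense in $\prod_{v\in\Sigma}O_v^r$. In particular the closure of $X(k)$ in $X(k_\Sigma)$ is open.
\end{lemma}
\begin{proof}
Take a dominant rational map $h:\ba^m_k\dashrightarrow X$. Choose $s_0\in k^m$ such that $h$ is smooth at $s_0$ and, for each $v\in\Sigma$, the line through $a:=h(s_0)$ and $x_v$ meets $X$ in three distinct points. Put $\psi(x,s):=h(s)\circ(a\circ x)$. Then $\psi(x_v,s_0)=x_v$, and $\psi(x_v,\cdot)$ is smooth at $s_0$.

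By the inverse function theorem there is a neighbourhood $O_v$ of $x_v$ such that $\psi(x,s)=x'$ has a solution $s\in k_v^m$ for all $x,x'\in O_v$. If $x\in X(k')$ lies in $\prod O_v^r$, weak approximation on $\ba^m_{k'}$ shows that the points $\psi(x,s)$ with $s\in(k')^m$ approximate every point of $\prod O_v^r$.
\end{proof}

Let $X^\circ\subset X$ be the open set where the second fundamental form is non-degenerate. It is dense, because the Gauss map is finite and the characteristic is zero.

\begin{lemma}\label{flex}
Let $n\geq3$ and $x\in X^\circ(K)$. If the second fundamental form at $x$ is isotropic over $K$, then $x$ is a tangential point of itself.
\end{lemma}
\begin{proof}
The lines with contact at least 3 at $x$ are parametrized by a smooth quadric of dimension $n-2\geq1$, whose $K$-points are Zariski dense. These lines do not all lie in $X$, since by the Lefschetz theorem $\bar X$ has no divisor of degree 2.
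\end{proof}

\subsection{Tori attached to a cubic surface.}\label{tori}
Let $S$ be a smooth cubic surface over $k$ with $S(k)\neq\emptyset$. Let $\Lambda$ be the set of the 27 lines of $\bar S$, let $U\subset S$ be their complement, and fix $p\in U(k)$. Let $\widehat Q$ be the group of units $u$ on $\bar U$ with $u(p)=1$. The exact sequence of Galois modules
\[0\ra\widehat Q\xrightarrow{\operatorname{div}}\bz^\Lambda\ra\Pic\bar S\ra0\]
is dual to an exact sequence of $k$-tori
\[1\ra T\ra P\xrightarrow{\pi}Q\ra1.\]
The torus $P$ is an open subset of a 27-dimensional $k$-vector space $\mathbb{V}$. Over $\bar k$ this space has coordinates $x_\ell$ for $\ell\in\Lambda$, and $P$ is the set where none of them vanishes. The scalars $\gm\subset P$ lie in $T$, because principal divisors have degree zero. Evaluation of units gives a morphism $\alpha:U\ra Q$ with $\alpha(p)=1$.

\begin{lemma}\label{pt}
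Assume $H^1(k,\Pic\bar S)=0$. Let $t_v\in Q(k_v)$ for all places $v$, with $t_v=1$ for almost all $v$. Then there is $q\in Q(k)$ such that $t_v\in q\cdot\pi(P(k_v))$ for all $v$.
\end{lemma}
\begin{proof}
Since $P$ is quasi-trivial, $H^1(K,T)=Q(K)/\pi(P(K))$ for every field $K\supset k$. The claim follows from the exactness of the Tate--Nakayama sequence
\[H^1(k,T)\ra\bigoplus_vH^1(k_v,T)\ra\Hom(H^1(k,\Pic\bar S),\bq/\bz)\]
(see \cite[Theorem I.4.20]{Mil}).
\end{proof}

\subsection{The Cayley plane.}\label{cayley}
Let $\omega$ be a skew-symmetric $6\times6$ matrix and let $a,b$ be vectors of length 6. Put $\pf_{ij}:=\partial\pf(\omega)/\partial\omega_{ij}$ for $i<j$, and extend this to a skew-symmetric matrix. Cartan's cubic form in 27 variables is $\pf(\omega)-a^t\omega b$. Its singular locus $\widehat{\mc}$ is given by
\begin{equation}\label{cartan}
\omega a=0,\qquad\omega b=0,\qquad\pf_{ij}=a_ib_j-a_jb_i.
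\end{equation}
It is the affine cone over the \textbf{Cayley plane} $E_6/P_1\subset\p^{26}$ (see e.g. \cite{Mv}). This is a homogeneous variety of dimension 16 which spans $\p^{26}$, and its Picard group is generated by $\mo(1)$. Hence distinct hyperplanes cut out distinct prime divisors on it.

Let $a=(1,\dots,1)$ and suppose $\omega a=0$. The matrix $(\pf_{ij})$ is either zero or the Pl\"ucker matrix of the plane $\ker\omega$. So it has the form $(b_j-b_i)$, where $b$ is unique up to adding a multiple of $a$, and $\omega b=0$ holds automatically. It follows that
\begin{equation}\label{cocycle}
\pf_{ij}+\pf_{jm}+\pf_{mi}=0.
\end{equation}
It also follows that the slice $a=(1,\dots,1)$ of $\widehat{\mc}$ is an affine space $\ba^{10}\times\ba^1$, with coordinates $\omega$ (subject to $\omega a=0$) and $b_1$.

\begin{lemma}\label{cell}
Let $\mc$ be a $k$-variety which is geometrically isomorphic to the Cayley plane and has points over every $k_v$. Then $\mc$ has an open subset isomorphic to $\ba^{16}_k$.
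\end{lemma}
\begin{proof}
The variety $\mc$ is homogeneous under the identity component of its automorphism group, which is semisimple. Projective homogeneous varieties satisfy the Hasse principle by a theorem of Harder \cite{Hd}, so $\mc$ has a rational point. Its stabilizer is a parabolic $k$-subgroup. The orbit of this point under the unipotent radical of an opposite parabolic $k$-subgroup is the required open set (see \cite{BT}).
\end{proof}

\subsection{Splitting a Brauer class.}
The next lemma is a variant of the fibration method with no bad fibres in codimension one (compare \cite{Sko}).

\begin{lemma}\label{brauer}
Let $W\subset\ba^m_k$ be open with complement of codimension at least 2. Let $W'\ra W$ be finite and generically \'etale, and let $\beta\in\Br(W')$ have odd order. For each finite place $v$, let $\Omega_v\subset W(k_v)$ be a non-empty open set such that $\beta$ vanishes on the fibre over every point of $\Omega_v$.

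Then for every finite set $\Sigma$ of finite places there is a point $c\in W(k)\cap\prod_{v\in\Sigma}\Omega_v$ such that the fibre $W'_c$ is \'etale and $\beta$ vanishes on it.
\end{lemma}
\begin{proof}
Shrink the $\Omega_v$ so that all fibres over them are \'etale, and fix $c_0\in W(k)$ with \'etale fibre. Enlarge $\Sigma$ so that it is non-empty and $\beta$ vanishes on $W'_{c_0}\otimes k_v$ for all finite $v\notin\Sigma$.

The lines through $c_0$ which meet $\ba^m\setminus W$ lie in a proper closed subset. So we can choose $c_1\in W(k)\cap\prod_{v\in\Sigma}\Omega_v$ such that the affine line $c(t)=c_0+t(c_1-c_0)$ lies in $W$. The preimage of this line in $W'$ extends to a finite scheme over $\ba^1_{\mo_{k,\Sigma'}}$ for some finite set $\Sigma'\supset\Sigma$ of finite places. After enlarging $\Sigma'$, the class $\beta$ extends to this scheme as well.

By strong approximation away from the archimedean places, choose $t\in k$ close to 1 at $\Sigma$, close to 0 at $\Sigma'\setminus\Sigma$, and integral at all other finite places. Put $c=c(t)$. Then $\beta$ vanishes on $W'_c\otimes k_v$ at every place $v$:
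\begin{itemize}
\item for $v\in\Sigma$, because $c\in\Omega_v$;
\item for $v\in\Sigma'\setminus\Sigma$, because the cover is \'etale over $c_0$ and evaluation of a Brauer class is locally constant;
\item for finite $v\notin\Sigma'$, because the points of the fibre are integral and the ring of integers of a local field has trivial Brauer group;
\item for archimedean $v$, because $\beta$ has odd order.
\end{itemize}
The Albert--Brauer--Hasse--Noether theorem shows that $\beta$ vanishes on $W'_c$.
\end{proof}

\section{Some sheaves of rank 3 and their moduli.}
In this section $S$, $U$ and $p$ are as in \S\ref{tori}.

\subsection{Some matrices of linear forms.}\label{matrices}
In this subsection we work over $\bar k$. Write $\bar S$ as the blow-up of the plane $\p(V)$ at six points, represented by vectors $w_1,\dots,w_6\in V$. Let $[\cdot,\cdot,\cdot]$ be a volume form on $V$ and put $u_{ij}:=[w_i,w_j,\cdot]\in V^*$. Let $g_i$ be an equation of the conic through the five points other than $w_i$. The 27 lines are the six exceptional curves and the strict transforms of the 21 curves $u_{ij}=0$ and $g_i=0$.

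We view $A\in\Mat_3\otimes V$ as a linear map $u\mapsto A(u)$ from $V^*$ to $3\times3$ matrices. For a quadratic form $g=u_1u_4-u_2u_3$ on $V$, put
\[f(u):=\det A(u),\qquad\theta(g):=\det\begin{pmatrix}A(u_1)&A(u_2)\\A(u_3)&A(u_4)\end{pmatrix}.\]
As a function of $\left(\begin{smallmatrix}u_1&u_2\\u_3&u_4\end{smallmatrix}\right)\in\Mat_2\otimes V^*$, the second determinant is an invariant of degree 6 of $SL_2\times SL_2$. By the first fundamental theorem for $SO_4$ acting on three vectors, it is a cubic form in the coefficients of $g$. So the notation $\theta(g)$ makes sense. Clearly $\theta(uu')=f(u)f(u')$. For $A=\diag(z_1,z_2,z_3)$ with $z_i\in V$ we have
\begin{equation}\label{diag}
f(u)=u(z_1)u(z_2)u(z_3),\qquad\theta(g)=g(z_1)g(z_2)g(z_3).
\end{equation}
Put $\theta_i:=\theta(g_i)$ and define a skew-symmetric matrix $\omega$ by
\[\omega_{ij}:=\frac{f(u_{ij})}{\prod_{m\neq i,j}[w_i,w_j,w_m]}.\]

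\begin{lemma}\label{relations}
Let $a=(1,\dots,1)$. The map $f\mapsto\omega$ is a linear isomorphism from cubic forms on $V^*$ to skew-symmetric matrices with $\omega a=0$. There are non-zero constants $\lambda_i$, independent of $A$, such that $(a,\omega,b)\in\widehat{\mc}$ for $b_i:=\lambda_i\theta_i$.
\end{lemma}
\begin{proof}
For fixed $i$ the five vectors $u_{ij}$ lie in the 2-dimensional space $w_i^\perp$. Lagrange interpolation for the binary cubic $f|_{w_i^\perp}$ gives $\sum_j\omega_{ij}=0$. If $\omega=0$, then $f$ vanishes on six lines, so $f=0$. Both spaces have dimension 10, and the first claim follows.

The pencil of conics through $w_3,\dots,w_6$ contains the five distinct members $g_1$, $g_2$, $u_{34}u_{56}$, $u_{35}u_{46}$ and $u_{36}u_{45}$. The values of a binary cubic at five distinct points satisfy a linear relation with non-zero coefficients. So there is an identity
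\[\lambda\theta_2-\lambda'\theta_1=\mu\,\omega_{34}\omega_{56}+\mu'\omega_{35}\omega_{46}+\mu''\omega_{36}\omega_{45}\]
whose five coefficients are non-zero and independent of $A$.

Take $A=\diag(w_1,w_2,z)$ with $z$ variable. Then $\theta_1=\theta_2=0$ and the first two rows of $\omega$ vanish. The remaining $4\times4$ block kills $(1,1,1,1)$, so $\pf_{12}=0$. As functions of $z$, the three monomials on the right define the three singular conics of the pencil. They therefore satisfy only one linear relation up to a scalar. Thus the right hand side is a non-zero multiple of $\pf_{12}$.

By symmetry $\pf_{ij}=\lambda_{ij}\theta_j-\lambda_{ji}\theta_i$ with all $\lambda_{ij}\neq0$. The $\theta_i$ are linearly independent, as one sees at $A=\diag(w_i,w_i,w_i)$. So (\ref{cocycle}) shows that $\lambda_{ij}$ depends only on $j$. Call it $\lambda_j$. Then $\pf_{ij}=b_j-b_i$, and we conclude by \S\ref{cayley}.
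\end{proof}

Let $R$ be the ring of invariants of $SL_3\times SL_3$ acting on $\Mat_3\otimes V$. Then $\Proj R$ is a normal variety of dimension 10.

\begin{lemma}\label{double}
The coefficients of $f$ together with $\theta_1$ define a finite morphism
\[\kappa:\Proj R\ra\p(1^{10},2)\]
of degree 2, whose covering involution is $A\mapsto A^t$. Each $\theta_i$ is an irreducible polynomial in $A$.
\end{lemma}
\begin{proof}
The first statement is a form of Teranishi's description of the invariants of two $3\times3$ matrices \cite{Ter}. We give a direct argument. Choose coordinates with $g_1=x_0x_2-x_1^2$ and put $A_i=A(x_i)$, so that $\theta_1=\det\left(\begin{smallmatrix}A_0&A_1\\A_1&A_2\end{smallmatrix}\right)$.

By Hilbert's theorem on the null cone, for finiteness it suffices to show that $A$ is unstable if $f=0$ and $\theta_1=0$. By \cite[Theorem 1.1]{EH}, a space of singular $3\times3$ matrices either maps some subspace into a subspace of smaller dimension, or is equivalent to the space of all skew-symmetric matrices. In the first case $A$ is unstable. In the second case we may take $A_iy=e_i\times y$ for a basis $e_0,e_1,e_2$. The equations
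\[e_0\times y+e_1\times y'=0,\qquad e_1\times y+e_2\times y'=0\]
force $y,y'\in\langle e_0,e_1\rangle\cap\langle e_1,e_2\rangle$, and then $y=y'=0$. So $\theta_1\neq0$ in this case.

This example also shows that $\det A_0$ does not divide $\theta_1$. Where $A_0$ is invertible we have $\theta_1=\det A_0\cdot\det(A_2-A_1A_0^{-1}A_1)$. Hence $\theta_1$ is irreducible, and likewise every $\theta_i$.

Source and target of $\kappa$ have the same dimension, so it remains to find the general fibre. Normalize $A_0=I$, $A_1=\diag(d_1,d_2,d_3)$ with distinct $d_i$, and $A_2=(y_{ij})$. Put
\begin{gather*}
r_1=y_{23}y_{32},\quad r_2=y_{13}y_{31},\quad r_3=y_{12}y_{21},\\
s=y_{12}y_{23}y_{31},\quad s'=y_{21}y_{32}y_{13}.
\end{gather*}
For any $t_1,t_2,t_3$ we have
\[\det(A_2-\diag(t_i))=\prod_i(y_{ii}-t_i)-\sum_i(y_{ii}-t_i)r_i+s+s'.\]
So $f$ determines the pairs $(d_i,y_{ii})$ up to order, and then $\sum r_i$, $\sum d_ir_i$ and $s+s'-\sum y_{ii}r_i$. Next, $\theta_1=\det(A_2-A_1^2)$ determines $\sum d_i^2r_i$. Therefore $\kappa(A)$ determines the $r_i$, the sum $s+s'$ and the product $ss'=r_1r_2r_3$. The orbit of a general $A$ is determined by $(d_i,y_{ii},r_i)$ and $s$. Transposition exchanges $s$ and $s'$, and $s\neq s'$ in general. This proves the lemma.
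\end{proof}

\subsection{Some stacks.}\label{stacks}

\begin{defn}
Let $\mm$ be the $k$-stack of torsion-free sheaves $E$ on $S$ of rank 3, with $c_1(E)=0$, $c_2(E)=3$ and $H^0(E)=0$, whose restriction to every geometric line is trivial of rank 3. For a line $\ell$, let $\mm_\ell\supset\mm$ be the stack obtained by dropping the condition on $\ell$. It is defined over the field of definition of $\ell$.
\end{defn}

For example, $I_{z_1}\oplus I_{z_2}\oplus I_{z_3}$ belongs to $\mm$ for all $z_1,z_2,z_3\in U$.

Given $\ell$, we choose the blow-down in \S\ref{matrices} so that $\ell$ is not contracted. Let $N\subset\Mat_3\otimes V$ be the open set where the 21 functions $f(u_{ij})$ and $\theta_i$ are non-zero. Define $N_\ell$ in the same way, omitting the function attached to $\ell$. On $\p(V)$ we have $\Hom(\mo(-1),\Omega^1(1))\cong V$. So $A$ defines a map $\mo(-1)^3\ra\Omega^1(1)^3$, whose cokernel we call $E_A$.

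\begin{lemma}\label{monad}
Pulling back $E_A$ to $\bar S$ gives isomorphisms
\[[N/(GL_3\times GL_3)]\cong\bar\mm,\qquad[N_\ell/(GL_3\times GL_3)]\cong\bar\mm_\ell.\]
The matrix $\diag(z_1,z_2,z_3)$ corresponds to $I_{z_1}\oplus I_{z_2}\oplus I_{z_3}$.
\end{lemma}
\begin{proof}
A sheaf in $\bar\mm_\ell$ is locally free near the six exceptional curves and trivial on them. So it is the pull-back of its direct image $E$ on $\p(V)$. The sheaf $E$ is trivial on some line and has no sections. Hence $H^0(E(j))=H^2(E(j))=0$ for $j=0,-1,-2$, and Riemann--Roch gives $h^1(E(j))=0,3,3$ respectively. Beilinson's spectral sequence (see \cite{OSS}) reduces to a functorial resolution
\[0\ra\mo(-1)^3\xrightarrow{A}\Omega^1(1)^3\ra E\ra0.\]
These constructions work in flat families. It remains to translate the conditions on the lines.

On the line $u=0$ we have $\Omega^1(1)\cong\mo\oplus\mo(-1)$, and the component $\mo(-1)^3\ra\mo(-1)^3$ of $A$ is $A(u)$. So $E_A$ is trivial of rank 3 on this line if and only if $f(u)\neq0$. In that case $A$ drops rank at only finitely many points, so $E_A$ is torsion-free with the required invariants.

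On a smooth conic $C\cong\p^1$ with equation $g$, the sheaf $E_A|_C$ is trivial if and only if $E_A|_C\otimes\mo_{\p^1}(-1)$ has no cohomology. A vector $z\in V$ induces a map between 2-dimensional spaces
\[H^1(\mo_{\p^1}(-3))\ra H^1(\Omega^1(1)|_C\otimes\mo_{\p^1}(-1)),\]
and the corresponding groups $H^0$ vanish. The cokernel of $z:\mo(-1)\ra\Omega^1(1)$ is $I_z$, so this map is singular exactly when $z\in C$. It is thus a $2\times2$ matrix of linear forms in $z$ with determinant proportional to $g$. Substituting $A$ for $z$, we see that $E_A|_C$ is trivial if and only if $\theta(g)\neq0$.
\end{proof}

In particular $\mm$ is smooth and geometrically irreducible. Put $M:=\Spec\Gamma(\mm,\mo)$. Then $\bar M$ is the affine open subset of $\Proj R$ defined by $N$. Let $M^s\subset M$ be the stable locus, that is, the locus of closed orbits with automorphism group $\gm$. After normalizing one $A(u)$ to be the identity, $A$ becomes a pair of matrices up to conjugation. The non-stable closed orbits are direct sums of pairs of sizes 1 and 2, which have $2+5$ moduli. So $M\setminus M^s$ has codimension 3.

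Over $M^s$ the stack $\mm$ is a $\gm$-gerbe. Let $\beta\in\Br(M^s)$ be its class. A point $m\in M^s(K)$ comes from a sheaf on $S_K$ if and only if $\beta(m)=0$, and the sheaf is then unique up to isomorphism. The derived fibre of the universal sheaf at $p$ has weight 1 and rank 3, so $3\beta=0$. The same remarks apply to $M_\ell:=\Spec\Gamma(\mm_\ell,\mo)$. In particular $\beta$ extends to $M_\ell^s$.

\begin{lemma}\label{taunu}
(1) There is an automorphism $\tau$ of $\mm$, defined over $k$, which corresponds to $A\mapsto A^t$. For $z_i\in U(K)$ we have $\tau(\bigoplus I_{z_i})\cong\bigoplus I_{z_i}$ over $K$.

(2) There is a unique $k$-morphism $\nu:M\ra Q$ such that
\[\nu(I_{z_1}\oplus I_{z_2}\oplus I_{z_3})=\alpha(z_1)\alpha(z_2)\alpha(z_3).\]
\end{lemma}
\begin{proof}
(1) Let $E^\vee$ be the derived dual of $E$, and let $\tau(E)$ be the cone of $R\Gamma(E^\vee)\otimes\mo\ra E^\vee$. This construction works in families and commutes with pull-back from $\p(V)$. On $\p(V)$ it is a contravariant functor which is fully faithful on objects without cohomology. By the Euler sequence it sends $\mo(-1)$ to $\Omega^1(1)[1]$ and $\Omega^1(1)$ to $\mo(-1)[1]$. Its action on $V=\Hom(\mo(-1),\Omega^1(1))$ is $SL(V)$-equivariant, hence a non-zero scalar. So $\tau(E_A)\cong E_{A^t}$. In the same way $\tau(I_z)\cong I_z$ over $\bar K$. As $I_z$ is simple, this also holds over $K$.

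(2) Rescale the $u_{ij}$ and $g_i$ so that they take the value 1 at a vector representing $p$. This multiplies each of our 21 functions by a constant. Every $u\in\widehat Q$ can then be written uniquely as $\prod u_{ij}^{n_{ij}}\prod g_i^{n_i}$ with $\sum n_{ij}+2\sum n_i=0$. Define $\nu$ over $\bar k$ by
\begin{equation}\label{nu}
\nu^*u:=\prod f(u_{ij})^{n_{ij}}\prod\theta_i^{n_i}.
\end{equation}
It has the required property by (\ref{diag}). The 21 functions are irreducible, so every unit on $\bar M$ is a constant times such a monomial. Hence a unit is determined by its values on diagonal matrices. So $\nu$ is unique, and therefore it is defined over $k$.
\end{proof}

\subsection{A double cover of the Cayley plane.}\label{cover}
Let $B:=\nu(M)$. For $q\in Q(k)$ put
\[\mc_q^0:=\{x\in P\mid q\cdot\pi(x)\in B\}/\gm\subset\p(\mathbb{V}).\]
Let $\mc_q$ be its closure, and let $\rho:\mc_q^0\ra B$ be the map $x\mapsto q\cdot\pi(x)$.

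\begin{prop}\label{key}
(1) $B$ is closed in $Q$, and $\nu:M\ra B$ is finite of degree 2 with covering involution $\tau$.

(2) $\mc_q$ is geometrically isomorphic to the Cayley plane.

(3) There are an open set $W\subset\mc_q$ with complement of codimension at least 2, a finite morphism $W'\ra W$, and a class $\beta'\in\Br(W')$ with $3\beta'=0$, which over a dense open subset of $W$ are the pull-backs of $\nu$ and $\beta$ along $\rho$.
\end{prop}
\begin{proof}
We first work over $\bar k$. By (\ref{nu}) we have $\nu(E_A)=\pi(x(A))$. Here $x(A)\in P$ has coordinate 1 at the exceptional curves and coordinates $f(u_{ij})$, $\theta_i$ at the other lines. After rescaling the coordinates of $\bar{\mathbb{V}}$, the point $x(A)$ is the point $(a,\omega,b)\in\widehat{\mc}$ of Lemma \ref{relations}.

The 45 monomials of Cartan's cubic correspond to the 45 triples of coplanar lines. They all have the same weight $-K_S$ under $T$, so $T$ preserves $\widehat{\mc}$. The torus $T$ acts transitively on the vectors $a$ with non-zero entries. The stabilizer of $(1,\dots,1)$ is a copy of $\gm$ acting with weight 1 on $\omega$ and weight 2 on $b$. By \S\ref{cayley} and Lemma \ref{relations}, the slice $a=(1,\dots,1)$ of $\widehat{\mc}$ is the affine space with coordinates $(f,\theta_1)$.

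It follows that the closed subvariety $(\widehat{\mc}\cap\bar P)/\bar T$ of $\bar Q$ is the open subset of $\p(1^{10},2)$ where all $\omega_{ij}$ and $b_i$ are non-zero. Under this identification $\nu$ is the restriction of $\kappa$. So (1) follows from Lemma \ref{double}. Moreover $\pi^{-1}(\bar B)=\widehat{\mc}\cap\bar P$. Translation by a lift of $q$ to $P(\bar k)$ gives (2).

For a line $\ell$, let $\mc_\ell\subset\bar\mc_q$ be the open set where $x_{\ell'}\neq0$ for all $\ell'\neq\ell$. Use a blow-down which does not contract $\ell$. The same description shows that $\mc_\ell$ is a torsor under $T/\gm$ over an open set $B_\ell\subset\p(1^{10},2)$, and that $\kappa^{-1}(B_\ell)=\bar M_\ell$.

Now return to $k$. The variety $\mc_q^0\times_BM$ is a torsor over $M$ under a torus, so it is geometrically integral. Let $\mc'$ be the normalization of $\mc_q$ in its function field. We claim that the pull-back of $\beta$ is unramified along every prime divisor $D$ of $\mc'$. To compute the residue we may replace $k$ by its algebraic closure in $k(D)$. So we may assume that $D$ is geometrically irreducible.

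Suppose the image of $D$ meets $\mc_q^0$. Since $M\setminus M^s$ has codimension 3, the generic point of $D$ maps to $M^s$, and the claim holds.

Otherwise, by \S\ref{cayley}, the image of $D$ is the divisor $x_\ell=0$ for a unique line $\ell$, and it meets $\mc_\ell$. This line is defined over $k$. The preimage of $\mc_\ell$ in $\bar\mc'$ is $\mc_\ell\times_{B_\ell}\bar M_\ell$, because this variety is normal and finite over $\mc_\ell$. It is smooth over $\bar M_\ell$. So the $k$-rational map $\mc'\dashrightarrow M_\ell^s$ is defined at the generic point of $D$. As $\beta$ extends to $M_\ell^s$, the claim follows.

By purity (see \cite[\S3.7]{CTSk}), the class extends to the smooth locus of $\mc'$, and it is still killed by 3. Take for $W$ the complement of the image of the singular locus of $\mc'$, and for $W'$ its preimage.
\end{proof}

Let $K$ be a completion of $k$. We call a subset of $\mm(K)$ \textbf{open} if its preimage in $Y(K)$ is open for every $K$-variety $Y$ mapping to $\mm$.

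\begin{lemma}\label{local}
Let $z_1,z_2,z_3\in U(K)$ satisfy $\alpha(z_1)\alpha(z_2)\alpha(z_3)\in q\cdot\pi(P(K))$. Let $\mg\subset\mm(K)$ be an open set containing $E_0=\bigoplus I_{z_i}$. Then there is a non-empty open set $\Omega\subset\mc_q^0(K)$ such that for every $c\in\Omega$ the fibre $\nu^{-1}(\rho(c))$ consists of two reduced $K$-points of $M^s$, both coming from sheaves in $\mg$.
\end{lemma}
\begin{proof}
Let $B^\circ\subset B$ be a smooth dense open set over which $\nu$ is \'etale, with preimage in $M^s$, and such that $\tau$ exchanges the two points of each fibre. An open subset of a Quot scheme gives a smooth morphism $Y\ra\mm_K$ with a $K$-point $y_0$ mapping to $E_0$.

For $y\in Y(K)$ near $y_0$, both $E_y$ and $\tau(E_y)$ lie in $\mg$, by Lemma \ref{taunu}. Moreover $\nu(E_y)$ lies in $q\cdot\pi(P(K))$, which is open in $Q(K)$. Since $Y$ is smooth, a general such $y$ maps to $B^\circ$, and $Y\ra B$ is smooth at $y$. So these $y$ fill a non-empty open subset of $B^\circ(K)\cap q\cdot\pi(P(K))$. Let $\Omega$ be its preimage under $\rho$.
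\end{proof}

\subsection{From sheaves to points.}\label{back}
The linear forms vanishing at $p$ define a rank 2 bundle $\mk$ on $S$ by
\[0\ra\mk\ra H^0(I_p(1))\otimes\mo_S\ra I_p(1)\ra0.\]
We relate $\mm$ to $S^{[4]}$ through extensions
\begin{equation}\label{ext}
0\ra\mk\ra E\ra I_Z(1)\ra0.
\end{equation}
As before, $K$ is a completion of $k$.

\begin{lemma}\label{four}
Let $z_1,z_2,z_3\in U(K)$ be such that $Z_0=\{z_1,z_2,z_3,p\}$ spans $\p^3$. Let $O\subset S^{[4]}(K)$ be an open neighbourhood of $Z_0$. There is an open set $\mg\subset\mm(K)$ containing $\bigoplus I_{z_i}$ such that, for each $E\in\mg$, the maps which give a sequence (\ref{ext}) with $Z\in O$ form a non-empty open subset of $\Hom(\mk,E)$.
\end{lemma}
\begin{proof}
Let $z\neq p$. The sheaf $I_z$ has no cohomology and $K_S=\mo(-1)$. Hence
\[\Ext^1(\mk,I_z)=\Ext^2(I_p(1),I_z)=\Hom(I_z,I_p)^*=0,\]
and also $\Ext^2(\mk,I_z)=0$.

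Evaluation at the $z_i$ identifies $H^0(I_p(1))$ with $K^3$, and then $\mk\subset\bigoplus I_{z_i}\subset\mo^3$. The quotient $(\bigoplus I_{z_i})/\mk$ is the kernel of $I_p(1)\ra\bigoplus\mo_{z_i}$, which is $I_{Z_0}(1)$.

In a flat family of sheaves $E$ with $\Ext^1(\mk,E)=\Ext^2(\mk,E)=0$, the spaces $\Hom(\mk,E)$ form a vector bundle. On its total space the injective maps with torsion-free cokernel form a Zariski open set. There the cokernels form a flat family, so they define a morphism to $S^{[4]}$. Hence we may take for $\mg$ the set of $E$ with $\Ext^1(\mk,E)=\Ext^2(\mk,E)=0$ which admit a sequence (\ref{ext}) with $Z\in O$.
\end{proof}

\begin{lemma}\label{Phi}
There is a rational map $\Phi:S^{[4]}\dashrightarrow S$ over $k$ with the following property. Let $K$ be any completion of $k$, and let $O\subset S(K)$ be an open set containing a tangential point. Then there are $z_1,z_2,z_3\in U(K)$ such that $Z_0=\{z_1,z_2,z_3,p\}$ spans $\p^3$, the map $\Phi$ is defined at $Z_0$, and $\Phi(Z_0)\in O$.
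\end{lemma}
\begin{proof}
We construct $\Phi$ as a composition $\Phi_2\Phi_1$ through $S^{[3]}$.

Choose $p',p''\in S(k)$ such that $p,p',p''$ span a plane. Some twisted cubic through these three points meets $S$ transversally. To see this, move any twisted cubic through them by a general projective transformation fixing their plane pointwise, and apply Kleiman's theorem off that plane.

Given $Z\in S^{[4]}$, the twisted cubic through $Z,p',p''$ meets $S$ in a residual scheme $Z'$ of length 3. The twisted cubic through $Z',p,p',p''$ meets $S$ in a residual scheme of length 3, which we call $\Phi_1(Z)$. Let $(z_1,z_2,z_3)\in S^3$ be general and $Z=\{z_1,z_2,z_3,p\}$. Then the first curve meets $S$ transversally, and the second curve coincides with the first. So $\Phi_1$ is defined at $Z$ and
\begin{equation}\label{cancel}
\Phi_1(\{z_1,z_2,z_3,p\})=\{z_1,z_2,z_3\}.
\end{equation}

Next let $S'$ be the blow-up of $S$ at two general rational points, a del Pezzo surface of degree 1. The system $|-2K_{S'}|$ has dimension 3 and makes $S'$ a double cover of a quadric cone. A smooth member $C$ has genus 2 and $\mo_C(C)=\mo_C(2K_C)$. The covering involution induces its hyperelliptic involution $\iota$.

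Suppose $Z_3\in S^{[3]}$ lies on a unique member $C$, which is smooth, and suppose $|2Z_3-2K_C|$ consists of a single divisor $Z_2$. We define $\Phi_2(Z_3)$ to be the third point of $S$ on the line spanned by $Z_2$, provided $Z_2$ avoids the exceptional curves and the line is not contained in $S$. These are open conditions, and we now show that they can be met.

Let $L$ be a $K$-line tangent to $S$ at $z\in S(K)$, with residual point in $O$. Moving $(z,L)$ slightly, we may assume that it is general. The members of $|-2K_{S'}|$ tangent to $L$ at $z$ then form a pencil whose general member is smooth. Take a smooth member $C$ defined over $K$. We have $\iota z\neq z$. Choose a general $z_2\in C(K)$ and a point $z_3\in C(K)$ close to $\iota z_2$ but different from it. Put $Z_3=z+z_2+z_3$.

No two points of $Z_3$ are exchanged by $\iota$. So $H^0(C,2K_C-Z_3)=0$, and $C$ is the only member through $Z_3$. Moreover
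\[2Z_3-2K_C\sim2z+2(z_3-\iota z_2),\]
and this class is close to that of $2z$. Since $2z\not\sim K_C$, the Abel map $C^{(2)}\ra\Pic^2C$ is a local isomorphism at $2z$. So $Z_2$ is unique and close to $2z$, and it spans a line close to $L$. Thus $\Phi_2$ is defined at $Z_3$ and $\Phi_2(Z_3)\in O$.

This remains true for all triples in $S(K)^3$ close to $(z,z_2,z_3)$. By (\ref{cancel}), a general such triple has the required properties.
\end{proof}

\section{Proof of the main theorem.}
We begin with surfaces.

\begin{prop}\label{surface}
Let $S$ be a smooth cubic surface over $k$ with $S(k)\neq\emptyset$ and $H^1(k,\Pic\bar S)=0$. Let $\Sigma$ be a finite set of finite places, and let $x_v\in S(k_v)$ be a second tangential point for each $v\in\Sigma$. Then $(x_v)$ lies in the closure of $S(k)$ in $S(k_\Sigma)$.
\end{prop}
\begin{proof}
We may assume $\Sigma\neq\emptyset$. For $v\in\Sigma$, let $L_v$ be a $k_v$-line which cuts out $2y_v+x_v$, where $y_v$ is a tangential point. Let $O_v$ be the neighbourhoods of the $y_v$ given by Lemma \ref{move}.

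For $v\in\Sigma$, apply Lemma \ref{Phi} to $O_v$ to get points $z_{1,v},z_{2,v},z_{3,v}$. Then apply Lemma \ref{four} to $\Phi^{-1}(O_v)$ to get an open set $\mg_v\subset\mm(k_v)$. For every other place put $z_{i,v}=p$ and $\mg_v=\mm(k_v)$. By Lemma \ref{pt} there is $q\in Q(k)$ with
\[\alpha(z_{1,v})\alpha(z_{2,v})\alpha(z_{3,v})\in q\cdot\pi(P(k_v))\quad\text{for all }v.\]
Lemma \ref{local} now gives a non-empty open set $\Omega_v\subset\mc_q^0(k_v)$ for every $v$. By Proposition \ref{key} (2) and Lemma \ref{cell}, the variety $\mc_q$ contains an open set $\ba^{16}_k$.

Restrict the cover of Proposition \ref{key} (3) to $W\cap\ba^{16}_k$. Shrink each $\Omega_v$ so that it lies in the part of $W\cap\ba^{16}_k$ where this cover and $\beta'$ are pulled back along $\rho$. Both points over a point of $\Omega_v$ come from sheaves, so $\beta'$ vanishes on these fibres. Lemma \ref{brauer} gives a rational point $c\in\prod_{v\in\Sigma}\Omega_v$ such that $\beta$ vanishes on
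\[\nu^{-1}(\rho(c))=\Spec k'\subset M^s.\]
Here $k'$ is a quadratic \'etale algebra split at $\Sigma$. We obtain a sheaf $E$ on $S_{k'}$ whose two localizations above each $v\in\Sigma$ lie in $\mg_v$.

By weak approximation in the $k'$-module $\Hom(\mk,E)$, there is a sequence (\ref{ext}) over $k'$ with $\Phi(Z)\in\prod_{v\in\Sigma}O_v^2$. So $S(k')$ meets $\prod_{v\in\Sigma}O_v^2$. By Lemma \ref{move} it is dense there.

Choose distinct points $y_v',y_v''\in O_v$ spanning a line close to $L_v$, and approximate $(y_v',y_v'')_{v\in\Sigma}$ by a point of $S(k')$. The line through this point and its conjugate is defined over $k$. Its third point on $S$ is rational and close to $x_v$ for every $v\in\Sigma$.
\end{proof}

From now on $X$ is a smooth cubic hypersurface of dimension $n\geq3$ with $X(k)\neq\emptyset$. We pass to surfaces by linear sections, as in \cite{Har}.

\begin{prop}\label{second}
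Let $\Sigma$ be a finite set of finite places, and let $x_v\in X(k_v)$ be a second tangential point for each $v\in\Sigma$. Then $(x_v)$ lies in the closure of $X(k)$ in $X(k_\Sigma)$.
\end{prop}
\begin{proof}
Choose a general point $a\in X(k)$, and let $G$ be the Grassmannian of 3-planes through $a$. Since $a$ is general, it lies on the base curve of a Lefschetz pencil on a smooth 3-dimensional linear section of $\bar X$. The vanishing cycles of this pencil generate the lattice $E_6$. So the geometric monodromy of the 27 lines over $G$ is the full Weyl group $W(E_6)$.

We have $H^1(W(E_6),\Pic\bar S)=0$ for a cubic surface $S$. Indeed, an element of $\Pic\bar S\otimes\bq$ is invariant modulo $\Pic\bar S$ only if it pairs integrally with all roots. Since $\Pic\bar S$ surjects onto the dual of $E_6$, such an element lies in $\Pic\bar S+\bq K_S$.

Let $x_v$ be a tangential point of $y_v$, and let $y_v$ be a tangential point of $z_v$. Such configurations, together with their two tangent lines, form a smooth irreducible variety: it is obtained from $X$ by twice taking an open subset of a projective bundle. After a small perturbation we may therefore assume that the two lines span a plane $\Pi_v$ which avoids $a$ and meets $X$ in a smooth curve.

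Every 3-plane close to $\langle\Pi_v,a\rangle$ contains a plane close to $\Pi_v$. The cubic curve in that plane has a $k_v$-point close to $z_v$, whose second tangential point on the curve is close to $x_v$.

Hilbert subsets of a rational variety are dense in its $k_\Sigma$-points (see \cite{Eke}). So there is a 3-plane in $G(k)$, close to $\langle\Pi_v,a\rangle$ for all $v\in\Sigma$, which cuts out a smooth surface $S$ whose lines have Galois group $W(E_6)$. Then $a\in S(k)$ and $H^1(k,\Pic\bar S)=0$. Apply Proposition \ref{surface}.
\end{proof}

\begin{theorem}\label{tang}
Let $\Sigma$ be any finite set of places, and let $x_v\in X(k_v)$ be a tangential point for each $v\in\Sigma$. Then $(x_v)$ lies in the closure of $X(k)$ in $X(k_\Sigma)$.
\end{theorem}
\begin{proof}
Let $L_v$ be a $k_v$-line which cuts out $2z_v+x_v$. Moving it slightly, we may assume $z_v\in X^\circ$. Choose a totally imaginary quadratic extension $k'=k(\sqrt d)$ such that, for each finite $v\in\Sigma$, the algebra $k'\otimes k_v$ is a field over which the second fundamental form at $z_v$ is isotropic. By Lemma \ref{flex}, the point $z_v$ is a second tangential point of itself over that field.

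Let $\ma'$ be the closure of $X(k')$ in $\prod_{v\in\Sigma}X(k'\otimes k_v)$. By Proposition \ref{second} over $k'$ and compactness, $\ma'$ contains a point whose finite components are the $z_v$. The set $\ma'$ is open by Lemma \ref{move}, and $X(\mathbb{C})$ is connected. So $\ma'$ contains a neighbourhood of $(z_v)_{v\in\Sigma}$.

Let $\gamma_v$ be a $k_v$-analytic arc on $X$ with $\gamma_v(0)=z_v$ and tangent line $L_v$. For small non-zero $\epsilon_v\in k_v$, the point $(\gamma_v(\epsilon_v\sqrt d))_v$ lies in $\ma'$, and the line joining it to its conjugate is close to $L_v$ for each $v$. Approximate it by a point of $X(k')$. The line through that point and its conjugate meets $X$ in a rational point close to $(x_v)$.
\end{proof}

\begin{lemma}\label{nochar}
The set $X(k_v)$ has no non-zero quadratic character in each of the following cases.

(1) $v$ is archimedean and $X(k_v)$ is connected.

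(2) $v$ is finite and $n\geq5$.

(3) $v$ lies outside a finite set depending on $X$.
\end{lemma}
\begin{proof}
A quadratic character is locally constant and vanishes at tangential points. This gives (1). It also gives (2) by Lemma \ref{flex}, since a $v$-adic quadratic form of rank at least 5 is isotropic.

For any geometric point $x$, consider the points $y$ such that the line $xy$ meets $X$ in three distinct points $x,y,z$ with $y,z\in X^\circ$. They form a dense open subset of $X$. Spread out this family of open sets and apply the Lang--Weil estimate. For almost all $v$, the reduction of every $x\in X(k_v)$ admits such a point $y$ over the residue field. Lift it to $X(k_v)$. The second fundamental forms at $y$ and $x\circ y$ are non-degenerate modulo $v$ and have rank at least 3, so they are isotropic. By Lemma \ref{flex} every quadratic character vanishes at these two points, and hence at $x$.
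\end{proof}

The last step follows Manin's construction of a group from chords \cite{Man}.

\begin{theorem}\label{main}
The closure of $X(k)$ in $X(\mathbf{A}_k)$ is defined by finitely many equations $\sum_v\phi_v(x_v)=0$, where the $\phi_v$ are quadratic characters, almost all zero.
\end{theorem}
\begin{proof}
Fix a finite set $\Sigma$. Put $\mx=X(k_\Sigma)$ and let $\ma\subset\mx$ be the closure of $X(k)$. We apply all constructions componentwise. The operation $\circ$ is defined and continuous on a dense open subset of $\mx^2$. The set $\ma$ is open and closed, it is stable under $\circ$, and by Theorem \ref{tang} it contains all tangential points.

\emph{Step 1: plane sections.} By a plane section we mean a non-empty product $C=\prod C_v(k_v)$, where each $C_v$ is a smooth plane section of $X_{k_v}$. Three general points of $\mx$ lie on one. Give $C$ the group law whose origin is a tangential point of $C$. Collinear triples then have a constant sum $h\in2C$, and the tangential points of $C$ form the subgroup $2C$.

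The set $\ma\cap C$ contains $2C$ and is stable under $(x,y)\mapsto h-x-y$. So it is an open subgroup, and $G_C:=C/(\ma\cap C)$ is an elementary abelian 2-group in which $x\circ y$ has the class of $x+y$.

\emph{Step 2: an equivalence relation.} When $x\circ y$ is defined, write $x\sim y$ if $x\circ y\in\ma$. On a plane section this means equality in $G_C$. So $\sim$ is transitive on general triples.

We claim that every $x\in\mx$ has a neighbourhood in which general pairs are related. Choose a general $a\in X(k)$. If $x',x''$ are close to $x$, then $(a\circ x')\circ x''$ is close to $a$, so it lies in $\ma$. Computing on the plane section through $a,x',x''$ gives $x'\sim x''$.

Let $O,O'$ be two such neighbourhoods. Suppose $O\times O'$ contained a related pair $(x,y)$ and an unrelated pair $(x',y')$. Both conditions are open, so we could take the four points general. Then $x'\sim x\sim y\sim y'$, a contradiction. Hence $\sim$ extends to a locally constant relation on $\mx^2$, and by density this is an equivalence relation. Its classes are open, so by compactness they form a finite set $G$. One of the classes is $\ma$. Let $\phi:\mx\ra G$ be the quotient map.

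\emph{Step 3: the group law.} If $x,x',y$ are general and $x\sim x'$, then $x\circ y\sim x'\circ y$ by Step 1. So $\phi(x)+\phi(y):=\phi(x\circ y)$ is well defined. For each plane section, $\phi$ induces an additive injection $G_C\ra G$ sending 0 to $\ma$. Any three elements of $G$ lie in the image of some $G_C$. Therefore $G$ is an elementary abelian 2-group and $\ma=\phi^{-1}(0)$. By continuity $\phi$ has sum zero on every collinear triple.

\emph{Step 4: local components.} Fix a tangential point $o\in\mx$. Let $\phi_v(x_v)$ be the value of $\phi$ at the point obtained from $o$ by replacing $o_v$ with $x_v$. On a plane section through $o$, with origin $o$, the map $\phi$ is a homomorphism. So $\phi(x)=\sum_v\phi_v(x_v)$ for general $x$, and hence for all $x$.

Each $\phi_v$ vanishes at tangential points, by Theorem \ref{tang}. Given a collinear triple at $v$, complete it at every other place $w$ by $o_w,o_w$ and a tangential point of $o_w$. This shows that $\phi_v$ has sum zero on the given triple. After choosing a basis of $G$, we see that $\ma$ is defined by finitely many equations of the stated form.

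By Lemma \ref{nochar} (3), the places which occur in these equations lie in a finite set $\Sigma_0$ independent of $\Sigma$. So for $\Sigma\supset\Sigma_0$ the closure of $X(k)$ in $X(k_\Sigma)$ is the preimage of its closure in $X(k_{\Sigma_0})$. The theorem follows.
\end{proof}

\begin{coro}\label{mainco}
Let $\Sigma_0$ be the finite set of places at which $X(k_v)$ has a non-zero quadratic character. Then $X(k)$ is dense in $\prod_{v\notin\Sigma_0}X(k_v)$. If $\Sigma_0=\emptyset$, then $X$ satisfies weak approximation.
\end{coro}

\begin{rem}\label{open}
Non-zero quadratic characters do occur. If $v$ is real and $X(k_v)$ has two components, the characteristic function of the convex component is one. Our argument does not show that the classes detected by such characters contain rational points, because it ends by taking the third point of a nearly tangent line. By Theorem \ref{main}, this is the only part of the weak approximation conjecture for $X$ that is left.
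\end{rem}

\end{document}
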